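\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ua}{\mathbf{a}}
\newcommand{\uc}{\mathbf{c}}
\newcommand{\uf}{\mathbf{f}}
\newcommand{\us}{\mathbf{s}}
\newcommand{\uu}{\mathbf{u}}
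\newcommand{\uv}{\mathbf{v}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uY}{\mathbf{Y}}
\newcommand{\ual}{\boldsymbol{\alpha}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal measures of approximation to automatic numbers]
{Optimal measures of algebraic approximation\\ to automatic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $\xi$ be an irrational real number whose digits in some integer base form a $p$-automatic sequence. We show that there are infinitely many integers $n$ such that, for each $\eps>0$, the non-zero polynomials $P\in\bZ[T]$ of degree at most $n$ satisfy $|P(\xi)|\gg\|P\|^{-n-\eps}$. The exponent $n$ is best possible. For the Thue--Morse number, for $\sum 2^{-2^k}$ and for the sum of the reciprocals of the Fermat numbers, this holds whenever $n+1$ is a power of $2$. The proof rests on a zero estimate with optimal constant, obtained from Liouville's inequality in characteristic $p$.
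\end{abstract}

\maketitle

\section{Introduction}

We write $\|P\|$ for the maximum modulus of the coefficients of a polynomial $P$, and we put $H(\alpha)=\|P\|$ when $P$ is the minimal polynomial over $\bZ$ of an algebraic number $\alpha$. For a transcendental real number $\xi$, Mahler's exponent $w_n(\xi)$ is the infimum of the numbers $w$ such that $|P(\xi)|\gg\|P\|^{-w}$ for all non-zero $P\in\bZ[T]$ of degree at most $n$. The box principle gives $w_n(\xi)\ge n$. When equality holds, the methods of Wirsing and of Davenport and Schmidt \cite{DS} produce approximations to $\xi$ with the expected exponent $n+1$, both by algebraic numbers of degree at most $n$ and by algebraic integers of degree $n+1$. Equality holds for almost all $\xi$ by a theorem of Sprind\v{z}uk, and for $\xi=e$ by a theorem of Popken (see \cite{Bu}). It is known for few specific numbers.

For numbers with a self-similar structure, equality may fail in small degree, as it does for the extremal numbers of Roy \cite{Ro}. In large degree, the subspace theorem gives for these numbers a bound for $w_n$ which grows faster than any power of $n$ \cite{AB1}. Roy and Zelo \cite{RZ} proved explicit measures up to degree $6$ for a class of Markoff extremal numbers. They expected much stronger estimates to hold in all degrees, and left the question open.

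The same question arises for the other classical self-similar family. A sequence $(u_i)_{i\ge0}$ is \emph{$p$-automatic} if its \emph{kernel}, the set of subsequences $(u_{p^li+j})_{i\ge0}$ with $l\ge0$ and $0\le j<p^l$, is finite. For an irrational number $\xi$ with automatic digits, Adamczewski and Bugeaud \cite{AB2} showed that
\[
 w_n(\xi)\le (2n)^{c(\log 3n)(\log\log 3n)}.
\]
Becker conjectured that $\xi$ is an $S$-number, that is, $w_n(\xi)\ll n$. Galochkin \cite{Ga} obtained such a bound for values of solutions of Mahler equations of order one; see \cite[\S5]{AF2} for a recent account. Exact results mostly concern the degree $n=1$. Bugeaud \cite{Bu2} proved that $w_1(\xi)=1$ for the Thue--Morse numbers, and this was extended to large families in \cite{BHWY}.

The aim of this paper is to find the exact exponent in arbitrarily large degree.

\begin{theorem}
\label{thm:auto}
Let $p$ be a prime, let $b\ge2$ be an integer and let $(u_i)_{i\ge0}$ be a $p$-automatic sequence of rational numbers. Suppose that $\xi=\sum u_ib^{-i}$ is irrational. Then there are integers $1=d_0<d_1<d_2<\cdots$, whose ratios $d_{j+1}/d_j$ are bounded integers, such that
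\[
 w_n(\xi)=n \quad\text{for}\quad n=d_1-1,\ d_2-1,\ \dots
\]
\end{theorem}

Since $w_n$ is non-decreasing in $n$, this contains Becker's conjecture for $p$-automatic sequences. Some degrees have to be excluded, because the $2$-automatic number $\sum_k b^{-2^{sk}}$ has $w_n\ge 2^s-1$ for every $n$. For the best known examples, the degrees are explicit.

\begin{theorem}
\label{thm:order1}
Let $f\in\bZ[[z]]$ be a non-rational series which converges for $|z|<1$ and satisfies
\begin{equation}
\label{eq:order1}
 Q_2(z)f(z^2)=Q_1(z)f(z)+Q_0(z),
\end{equation}
where $Q_0,Q_1,Q_2\in\bZ[z]$ and each of $Q_1$, $Q_2$ has an odd coefficient. Let $b\ge2$ be an integer such that $Q_1Q_2$ vanishes at none of the points $b^{-2^k}$ with $k\ge0$. Then $\xi=f(1/b)$ is transcendental and
\[
 w_n(\xi)=n \quad\text{for}\quad n=2^j-1 \quad (j\ge1).
\]
In particular, $w_n(\xi)\le 2n-1$ for every $n\ge1$.
\end{theorem}

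This applies, for every $b\ge2$, to the series
\[
 \prod_{k\ge0}(1-z^{2^k}),\qquad
 \sum_{k\ge0}z^{2^k},\qquad
 \sum_{k\ge0}\frac{z^{2^k}}{1-z^{2^{k+2}}},\qquad
 \sum_{k\ge0}\frac{z^{2^k}}{1+z^{2^k}}.
\]
They give the Thue--Morse, Kempner and paperfolding numbers, and the sum of the reciprocals of the Fermat numbers. As far as we know, no value of $w_n$ with $n\ge2$ had been determined for any of these numbers.

\begin{corollary}
\label{cor:approx}
Let $\xi$ and $n$ be as in the displayed conclusion of Theorem \ref{thm:auto} or \ref{thm:order1}, and let $\eps>0$.
\begin{itemize}
\item[(i)] Each algebraic number $\alpha$ of degree at most $n$ satisfies $|\xi-\alpha|\gg H(\alpha)^{-n-1-\eps}$.
\item[(ii)] The inequality $|\xi-\alpha|\le H(\alpha)^{-n-1+\eps}$ holds for infinitely many algebraic numbers of degree at most $n$, and for infinitely many algebraic integers of degree $n+1$.
\item[(iii)] For each $\theta\in\bR$ and each large $X$, there is $P\in\bZ[T]$ of degree at most $n$ with $\|P\|\le X$ and $|\theta-P(\xi)|\le X^{-n+\eps}$.
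\end{itemize}
\end{corollary}

We do not know whether $w_n(\xi)=n$ for all large $n$. Our method also requires the self-similarity to lift a Frobenius map. It therefore does not apply to extremal numbers, and we do not answer the question of \cite{RZ} for them.

The above results come from a statement about power series. Let $C$ be a field of characteristic zero. We say that $g\in C((z))$ is \emph{normal in degree $n$} if there is a constant $c$ such that
\begin{equation}
\label{eq:normal}
 \ord_{z=0}P(z,g(z))\le (n+1)\deg_zP+c
\end{equation}
for each non-zero $P\in C[z,T]$ with $\deg_TP\le n$. By linear algebra, the factor $n+1$ cannot be lowered. For solutions of Mahler equations, Nishioka's zero estimate \cite[Ch.~4]{Ni} gives it up to a multiplicative constant. We call a power series $p$-automatic when its sequence of coefficients is.

\begin{theorem}
\label{thm:series}
Let $p$ be a prime and let $g\in C[[z]]$ be $p$-automatic and not rational. Then there is a sequence $(d_j)$ as in Theorem \ref{thm:auto} such that $g$ is normal in degree $d_j-1$ for each $j\ge1$. The series $f$ of Theorem \ref{thm:order1} is normal in degree $2^j-1$ for each $j\ge1$.
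\end{theorem}

The idea can be seen on $g=\sum z^{2^k}$ with $n=3$. Reducing $1,g,g^2,g^3$ modulo $2$ loses information, since $g$ becomes quadratic. However, the same space over $\bQ(z)$ has the basis $1,g,g_1,gg_1$, where $g_1=(g^2-g+z)/2\in\bZ[[z]]$. The reductions of these four series form a basis of a \emph{field} of degree $4$ over $\bF_2(z)$, and Liouville's inequality in that field yields \eqref{eq:normal}. In general, $d_j$ is the number of conjugates of $g$ modulo a power of a prime above $p$. The main difficulty is to show that these numbers are unbounded.

The algebraicity of automatic series modulo $p$, and the $p$-adic setting that we use, are due to Christol \cite{Ch1,Ch2}. The closest precedent for our argument is the case $n=1$ in \cite{BHWY}, where Han's results on quadratic series over finite fields show that Hankel determinants do not vanish.

Section \ref{sec:prelim} defines the conjugates of a series, Section \ref{sec:zero} proves the zero estimate, and Section \ref{sec:conj} completes the proof of Theorem \ref{thm:series}. The last two sections pass from series to numbers. There we use a dimension count in the spirit of Chudnovsky's graded Pad\'e approximations \cite{Chu}, and we work modulo the algebraic relations which hold along an orbit, as Adamczewski and Faverjon do in \cite{AF1}.

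\section{Preliminaries}
\label{sec:prelim}

A $p$-automatic series has finitely many distinct coefficients. The $p$-automatic series in $C[[z]]$ form a $C[z]$-module which is stable under $g(z)\mapsto g(z^N)$ for each $N\ge1$ \cite[Ch.~5--6]{AS}. Normality has similar properties.

\begin{lemma}
\label{lemma:normal}
The normality of $g\in C((z))$ in degree $n$ is unaffected by enlarging $C$. If $g$ is normal in degree $n$, then so are $g(z^N)$ and $\alpha+\beta g$, for any $N\ge1$ and any $\alpha,\beta\in C(z)$ with $\beta\neq0$.
\end{lemma}

\begin{proof}
For the first assertion, expand $P$ along a basis of the larger field over $C$. For $g(z^N)$, write $P=\sum_{i=0}^{N-1}z^iP_i(z^N,T)$. In both cases, the order of the value of $P$ is the least of the orders of the values of its components. For $\alpha+\beta g$, substitute $\alpha+\beta T$ for $T$ and clear a fixed denominator.
\end{proof}

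\begin{notation}
Until the end of Section \ref{sec:conj}, $K$ is a finite extension of $\bQ_p$, with ring of integers $\cO$, uniformizer $\pi$ and residue field $\bF$ of order $q$. We denote by $\cA$ the field of series $\sum_{i\in\bZ}c_iz^i$ whose coefficients $c_i\in K$ are bounded and tend to $0$ as $i\to-\infty$. It is complete for the absolute value $\max|c_i|$, has uniformizer $\pi$ and residue field $\bF((z))$, and contains $\cO[[z]]$. The closure of $K(z)$ in $\cA$ is denoted by $\cE$. Its residue field is $\bF(z)$.

Let $\Omega$ be the completion of a maximal unramified extension of $\cA$. Let $\cU$ be the closure of the union of the finite unramified extensions of $\cE$ in $\Omega$. The residue field of $\cU$ is a separable closure of $\bF(z)$. Its Galois group $G$ acts on $\cU$ by isometries, and the fixed field of an open subgroup is the corresponding finite unramified extension of $\cE$. We write $\cO_\cE$, $\cO_\cU$, $\cO_\Omega$ for the valuation rings, and we denote reduction modulo $\pi$ by a bar.
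\end{notation}

The map $\phi(\sum c_iz^i)=\sum c_iz^{qi}$ induces the $q$-th power map on $\bF((z))$. By Hensel's lemma, it extends uniquely to an isometric endomorphism of $\Omega$ which induces the $q$-th power map on the residue field. This extension preserves each finite unramified extension of $\cE$ and commutes with $G$ on $\cU$. The residue field of each of the fields above has the basis $1,z,\dots,z^{q-1}$ over its subfield of $q$-th powers. Hence each $u\in\Omega$ has a unique expansion
\begin{equation}
\label{eq:cartier}
 u=\sum_{j=0}^{q-1}z^j\phi(\Lambda_ju).
\end{equation}
The operators $\Lambda_j$ preserve each of these fields and satisfy $|\Lambda_ju|\le|u|$ and $\Lambda_j(\phi(v)u)=v\Lambda_ju$. On power series, they are given by $\Lambda_j(\sum c_iz^i)=\sum c_{qi+j}z^i$.

The \emph{conjugates} of $g\in\cO_\cU$ are the elements $\sigma g$ with $\sigma\in G$. For $m\ge0$, the set
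\[
 G_m=\{\sigma\in G\,;\ \sigma g\equiv g \bmod \pi^m\}
\]
is an open subgroup of $G$. Its index $d(g,m)$ is the number of classes of conjugates of $g$ modulo $\pi^m$. In particular $d(g,0)=1$.

\begin{lemma}
\label{lemma:conj}
Suppose that $\uu\in\cO[[z]]^r$ satisfies $\uu=M\phi(\uu)+\uv$, where the matrix $M$ and the column $\uv$ have entries in $\cO_\cE$. Then each coordinate $g$ of $\uu$ lies in $\cU$, and $d(g,m+1)/d(g,m)$ is an integer at most $q^r$ for each $m\ge0$.
\end{lemma}

\begin{proof}
Write $\ux^{(q)}$ for the column of the $q$-th powers of the coordinates of $\ux$. The map
\begin{equation}
\label{eq:wp}
 \wp(\ux)=\ux-\bar M\ux^{(q)}
\end{equation}
is an endomorphism of the group $\mathbb{G}_a^r$ over $\bF(z)$ whose differential is the identity. It is thus a separable isogeny, of degree at most $q^r$ by B\'ezout's theorem.

Suppose that $\uu=\uu'+\pi^m\ux$ with $\uu'\in\cO_\cU^r$ and $\ux\in\cO_\Omega^r$, as is the case for $m=0$. Then $\ux-M\phi(\ux)\in\cO_\cU^r$. So $\wp(\bar\ux)$, and therefore $\bar\ux$, has its coordinates in the separably closed residue field of $\cU$. This gives a similar decomposition for $m+1$. In the limit, we get $\uu\in\cU^r$.

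The differences $\sigma\uu-\uu$ belong to the $\cO$-module $S$ of solutions of $\ux=M\phi(\ux)$ in $\cO_\cU^r$. Since $S/\pi S$ embeds in the kernel of $\wp$ and $\cO$ is complete, $S$ is generated by $r$ elements. The same is then true of the module generated by the elements $\sigma g-g$ with $\sigma\in G_m$. This module lies in $\pi^m\cO_\cU$, so it meets at most $q^r$ classes modulo $\pi^{m+1}$. Thus $[G_m:G_{m+1}]\le q^r$.
\end{proof}

\section{A zero estimate}
\label{sec:zero}

Here we show that each of the numbers $d(g,m)$ gives a degree of normality. The first step is a variant of Krasner's lemma.

\begin{lemma}
\label{lemma:krasner}
Let $g\in\cO_\cU$ and let $P\in\cE[T]$ be non-zero of degree less than $d(g,m)$. Then $|P(\sigma g)-P(g)|<|P(g)|$ for each $\sigma\in G_m$.
\end{lemma}

\begin{proof}
Each element of $G$ extends to an isometric automorphism of an algebraic closure of $\cU$, and this extension permutes the roots of $P$. If the disc $|x-g|\le|\pi|^m$ contained a root of $P$, then so would each of its $d(g,m)$ disjoint conjugate discs, which is impossible. So each root $\beta$ of $P$ satisfies $|g-\beta|>|\pi|^m\ge|\sigma g-g|$. The quotient $P(\sigma g)/P(g)$ is therefore a product of factors $(\sigma g-\beta)/(g-\beta)$ at distance less than $1$ from $1$.
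\end{proof}

\begin{proposition}
\label{prop:zero}
Suppose that $g\in\cO[[z]]\cap\cU$ has infinitely many conjugates. Then $g$ is normal in degree $d(g,m)-1$ for each $m\ge0$.
\end{proposition}

\begin{proof}
Put $d=d(g,m)$. The hypothesis implies that $g$ is transcendental over $\cE$. So $V=\cE+\cE g+\dots+\cE g^{d-1}$ has dimension $d$ over the complete field $\cE$, and $V\cap\cO_\cU$ is a free $\cO_\cE$-module of rank $d$. Choose a basis $e_1,\dots,e_d$ of this module. A small perturbation of a basis is again a basis, and polynomials of absolute value $1$ are units of $\cO_\cE$. We may therefore assume that $e_i=E_i(z,g)$ with $E_i\in K[z,T]$ and $\deg_TE_i<d$. Then $e_i\in\cO[[z]]$, and $\bar e_1,\dots,\bar e_d$ are linearly independent over $\bF(z)$.

By Lemma \ref{lemma:krasner}, each $\bar e_i$ is fixed by $G_m$. So these elements form a basis of an extension $L$ of $\bF(z)$ of degree $d$.

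Fix a non-zero $D\in K[z]$ such that $DT^j\in\sum_iK[z]E_i$ for $0\le j<d$. Let $P\in K[z,T]$ be non-zero with $\deg_TP<d$, and put $h=\deg_zP$. Then $DP=\sum c_iE_i$ with $c_i\in K[z]$ and $\deg c_i\le h+O(1)$, where the implied constants, here and below, do not depend on $P$. After multiplying $P$ by a constant, we have $\max|c_i|=1$. The series $u=D(z)P(z,g)$ then lies in $\cO[[z]]$, and $\bar u=\sum\bar c_i\bar e_i$ is a non-zero element of $L$. Clearly
\[
 \ord P(z,g)\le\ord u\le\ord\bar u.
\]

The norm of $\bar u$ from $L$ to $\bF(z)$ is the value at $(\bar c_1,\dots,\bar c_d)$ of a fixed form of degree $d$ with coefficients in $\bF(z)$. As it is not zero, its order is at most $dh+O(1)$. Extend $\ord$ to the residue field of $\Omega$. Each conjugate $\sum\bar c_i\,\sigma\bar e_i$ of $\bar u$ has order bounded below independently of $P$. It follows that $\ord\bar u\le dh+O(1)$.
\end{proof}

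\section{The number of conjugates}
\label{sec:conj}

We now prove that the series of Theorem \ref{thm:series} have infinitely many conjugates. Otherwise, the traces of their powers would be elements of $\cE$ satisfying Mahler equations. The next lemma will show that these traces are rational functions.

\begin{lemma}
\label{lemma:rational}
Let $\us\in\cO_\cE^r$ be a column with first coordinate $s_1=1$. Suppose that
\[
 \pi^aD\,\phi(\us)=M\us,
\]
where $a\ge0$, where $D\in\cO[z]$ has $|D|=1$, and where $M$ has entries in $\cO[z]$. If $a>0$, suppose moreover that, modulo $\pi^m$, the $s_i$ are congruent to fractions having a common denominator of absolute value $1$, with numerators and denominator of degree $O(m)$. Then $\us\in K(z)^r$.
\end{lemma}

\begin{proof}
Let $W_N$ be the $\cO$-module generated by the products $z^js_i$ with $0\le j<N$. Let $L_m(N)$ be the length of its image in $\cO_\cE/\pi^m\cO_\cE$. Since $s_1=1$, we have $L_m(N)\ge Nm$. Put
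\[
 \lambda_m=\sup_{N\ge1}\,\big(L_m(N)-Nm\big).
\]
Modulo $\pi^m$, the $s_i$ are always congruent to fractions with a common denominator of absolute value $1$. If $\nu$ bounds the degrees of the numerators, then $L_m(N)\le(N+\nu)m$. So $\lambda_m$ is finite, and $\lambda_m=O(m^2)$ when $a>0$.

Let $c$ be an integer which bounds the degrees of the entries of $M$. By \eqref{eq:cartier}, the image modulo $\pi^m$ of $\sum_{j=0}^{q-1}z^j\phi(W_N)$ has length $qL_m(N)$. Multiplication by $\pi^aD$ embeds it in the image of $W_{qN+c}$ modulo $\pi^{m+a}$, and more precisely in the part of that image which vanishes modulo $\pi^a$. Hence
\[
 qL_m(N)\le L_{m+a}(qN+c)-L_a(qN+c)\le (qN+c)m+\lambda_{m+a}.
\]
This gives $q\lambda_m\le\lambda_{m+a}+cm$ and, by iteration,
\[
 \lambda_m\le q^{-j}\lambda_{m+ja}+c\sum_{i=0}^{j-1}q^{-i-1}(m+ia)
 \qquad (j\ge1).
\]
Whether $a=0$ or $a>0$, the first term tends to $0$ as $j\to\infty$. Thus $\lambda_m\le cm+O(1)$.

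Suppose that $s_i\notin K(z)$ for some $i$, and take $N=c+1$. Then $W_N$ has rank at least $2N$, so $L_m(N)\ge2Nm-O(1)$. This gives $\lambda_m\ge(c+1)m-O(1)$, a contradiction.
\end{proof}

For automatic series, the growth condition will come from the fact that the operators $\Lambda_j$ improve convergence. Estimates of this kind go back to Dwork and to Monsky and Washnitzer \cite{MW}. We prove the form that we need.

Let $\cE'$ be a finite unramified extension of $\cE$, with valuation ring $\cO'$ and residue field $L$. Choose a generator $\bar y$ of $L$ over $\bF(z)$ which is integral over $\bF[z]$. Lift its minimal polynomial to a monic $F\in\cO[z][Y]$, and let $y\in\cO'$ be the root of $F$ above $\bar y$. Let $D\in\cO[z]$ be any multiple of the discriminant of $F$ with $|D|=1$, and put
\[
 A=\cO[z,1/D,y].
\]
Then $A\cap\pi\cO'=\pi A$, and $\bar A=A/\pi A$ is \'etale over $\bF[z]$. So $\bar A$ is integrally closed in $L$, and $\bar A=\sum_{j=0}^{q-1}z^j\bar A^{\,q}$. For real $N\ge0$, let $A_N$ be the $\cO$-module generated by the monomials of degree at most $N$ in the three generators $z$, $1/D$ and $y$.

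\begin{lemma}
\label{lemma:contract}
There is a constant $c$ such that, for all $N\ge0$, all integers $m\ge0$ and all $j$,
\[
 \phi(A)\subseteq A+\pi^m\cO'
 \quad\text{and}\quad
 \Lambda_j(A_N)\subseteq A_{N/q+cm}+\pi^m\cO'.
\]
\end{lemma}

\begin{proof}
Let $I_c$ be the set of sums $\sum_{i\ge1}\pi^iu_i$ with $u_i\in A_{ci}$. It is closed under addition and multiplication. The union $I$ of the sets $I_c$ is an $A$-module containing $\pi A$, and $(A+I)\cap\pi\cO'=I$.

We first show that $\theta=\phi(x)-x^q$ lies in $I$ for each generator $x$. This is clear for $x=z$. Otherwise $x$ is a root of a polynomial $H\in\cO[z][Y]$ whose derivative $H_Y(z,x)$ is a unit of $A$, namely $DY-1$ or $F$. We have $H(z^q,x^q+\theta)=0$, while
\[
 H(z^q,x^q)\equiv0 \quad\text{and}\quad H_Y(z^q,x^q)\equiv H_Y(z,x)^q \pmod{\pi A}.
\]
Taylor's formula therefore gives a polynomial equation
\[
 \theta=\pi a_0+\pi a_1\theta+\sum_{l\ge2}a_l\theta^l
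\]
with coefficients $a_l$ in some $A_{c_0}$. It has only one solution in $\pi\cO'$. This solution is $\sum_{i\ge1}\pi^i\theta_i$, where $\theta_1=a_0$ and
\[
 \theta_i=a_1\theta_{i-1}+\sum_{l\ge2}a_l\sum_{i_1+\dots+i_l=i}\theta_{i_1}\cdots\theta_{i_l}
 \qquad(i\ge2).
\]
By induction $\theta_i\in A_{(2i-1)c_0}$, and so $\theta\in I$. It follows that $\phi(A)\subseteq A+I$, which gives the first inclusion.

Call a monomial \emph{reduced} if its three exponents are less than $q$. For each reduced $\mu$, there are $\mu_0,\dots,\mu_{q-1}\in A$ such that $\mu-\sum z^j\phi(\mu_j)$ lies in $\pi\cO'$, and hence in $I$. Choose $c$ so large that $A_c$ contains all the $\mu_j$, and that $I_c$ contains these differences as well as the products $\mu(x^q-\phi(x))$, for all reduced $\mu$ (including $\mu=1$) and all generators $x$.

A monomial of degree at most $N$ has the form $\mu x_1^q\cdots x_t^q$, where $\mu$ is reduced, the $x_i$ are generators and $t\le N/q$. On writing $x_i^q=\phi(x_i)+(x_i^q-\phi(x_i))$ and expanding, we see that it is the sum of $\sum_jz^j\phi(\mu_jx_1\cdots x_t)$ and of finitely many terms $\phi(\nu)w$ with $\nu\in A_{N/q}$ and $w\in I_c$. Its image under $\Lambda_j$ is thus the sum of $\mu_jx_1\cdots x_t\in A_{N/q+c}$ and of the terms $\nu\Lambda_j(w)$.

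We now prove the second inclusion by induction on $m$, the case $m=0$ being trivial. Let $m\ge1$ and write $w=\sum\pi^iu_i$ with $u_i\in A_{ci}$. For $1\le i<m$, the induction hypothesis gives
\[
 \Lambda_j(u_i)\in A_{ci/q+c(m-i)}+\pi^{m-i}\cO'\subseteq A_{cm}+\pi^{m-i}\cO'.
\]
So $\Lambda_j(w)\in A_{cm}+\pi^m\cO'$, and the inclusion follows.
\end{proof}

\begin{proposition}
\label{prop:infinite}
A non-rational $p$-automatic series $g\in\cO[[z]]$ lies in $\cU$ and has infinitely many conjugates. The ratios $d(g,m+1)/d(g,m)$ are bounded integers.
\end{proposition}

\begin{proof}
Let $\cN_l$ be the set of images of $g$ under products of at least $l$ operators $\Lambda_j$. The set $\cN_0$ is finite. By \eqref{eq:cartier}, Lemma \ref{lemma:conj} applies to the column of its elements. So $g\in\cU$ and the ratios are bounded integers.

Suppose that $g$ has finitely many conjugates. Then $g$ lies in a finite unramified Galois extension $\cE'$ of $\cE$, and $\cN_0\subset\cO'$. The decreasing sequence $(\cN_l)$ is eventually equal to a set $\cN$. This set is stable under the $\Lambda_j$, and each of its elements has the form $\Lambda_ju$ with $u\in\cN$. For large $l$, the series $g$ is a combination over $\bZ[z]$ of the series $\phi^l(u)$ with $u\in\cN$. To reach a contradiction, it suffices to show that each $u\in\cN$ is rational.

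The column $\uu$ of the elements of $\cN$ satisfies $\uu=M\phi(\uu)$ for a matrix $M$ over $\bZ[z]$. The associated isogeny \eqref{eq:wp} is a finite morphism. We may therefore choose $D$, in the definition of $A$, so that it is finite over $\bF[z,1/\bar D]$.

We claim that $\cN\subset A+\pi^m\cO'$ for each $m$. Suppose that $\uu=\uv+\pi^m\ux$, where $\uv$ has coordinates in $A$ and $\ux$ has coordinates in $\cO'$. Then
\[
 \pi^m(\ux-M\phi(\ux))=M\phi(\uv)-\uv.
\]
By Lemma \ref{lemma:contract}, the right side has coordinates in $A+\pi^{m+1}\cO'$. As $A\cap\pi^m\cO'=\pi^mA$, the coordinates of $\wp(\bar\ux)$ lie in $\bar A$. Those of $\bar\ux$ are then elements of $L$ integral over $\bar A$, so they lie in $\bar A$. The claim follows by induction.

Let $N_m$ be the least integer $N\ge0$ such that $\cN\subset A_N+\pi^m\cO'$. Each element of $\cN$ is the image of an element of $\cN$ under some $\Lambda_j$. So Lemma \ref{lemma:contract} gives $N_m\le N_m/q+cm$, whence
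\begin{equation}
\label{eq:growth}
 N_m\le 2cm.
\end{equation}

Fix $t\ge1$. Let $\us$ be the column formed by $1$ and by the traces from $\cE'$ to $\cE$ of all products of $t$ elements of $\cN$. Each trace $\Tr(y^l)$ is a polynomial in $\cO[z]$ of degree $O(l)$. Hence the trace of an element of $A_N$ is the quotient by $D^N$ of a polynomial of degree $O(N)$. By \eqref{eq:growth}, the column $\us$ satisfies the growth condition of Lemma \ref{lemma:rational}.

The relation $\uu=M\phi(\uu)$ shows that the $K(z)$-span of the coordinates of $\us$ is contained in that of the coordinates of $\phi(\us)$. The second span has dimension at most that of the first, so they coincide. After clearing denominators, we obtain a relation of the form required in Lemma \ref{lemma:rational}.

Thus $\Tr(u^t)\in K(z)$ for each $u\in\cN$ and each $t\ge1$. By Newton's identities, $u$ is algebraic over $K(z)$. In characteristic zero, an algebraic power series with finitely many distinct coefficients is rational, by Szeg\H{o}'s theorem (see also \cite[Thm.~5.1.7]{Ni}). This is the required contradiction.
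\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:series}]
The coefficients of $g$ generate a finitely generated field, which embeds in a finite extension $K$ of $\bQ_p$. By Lemma \ref{lemma:normal}, we may assume that $g\in\cO[[z]]$. Propositions \ref{prop:zero} and \ref{prop:infinite} then give the first assertion, with $(d_j)$ the sequence of distinct values of $d(g,m)$.

For the second assertion, take $K=\bQ_2$, so that $|Q_1|=|Q_2|=1$. Lemma \ref{lemma:conj} applies to $f$ with $r=1$. Thus $f\in\cU$ and each ratio $d(f,m+1)/d(f,m)$ is $1$ or $2$. Suppose that $f$ has finitely many conjugates, and so lies in a finite unramified Galois extension of $\cE$. For $1\le i\le t$, equation \eqref{eq:order1} gives
\[
 Q_2^{\,t}\,\phi(\Tr f^i)=Q_2^{\,t-i}\Tr\big((Q_1f+Q_0)^i\big).
\]
So Lemma \ref{lemma:rational} applies with $a=0$ to $1,\Tr f,\dots,\Tr f^t$. As $t$ is arbitrary, $f$ is algebraic over $\bQ_2(z)$, and hence over $\bQ(z)$. This contradicts Fatou's theorem, according to which an algebraic series in $\bZ[[z]]$ converging for $|z|<1$ is rational. Therefore $d(f,m)$ runs through all powers of $2$, and Proposition \ref{prop:zero} applies.
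\end{proof}

\section{Linear recurrences}
\label{sec:rec}

Fix a prime $p$ and an integer $b\ge2$, and put $B_k=b^{p^k}$ and $z_k=1/B_k$. Let $M\in\GL_r(\bQ(z))$, and let $(\ua_k)$ be a sequence of rows in $\bQ^r$ such that
\begin{equation}
\label{eq:rec}
 \ua_{k+1}=\ua_kM(z_k)
\end{equation}
for all large $k$. In this section we show that, along an arithmetic progression, this sequence has the same algebraic relations as a row of rational functions of one variable.

\begin{proposition}
\label{prop:param}
There exist integers $\ell,N\ge1$, a field $C$ of characteristic zero and a row $\ual\in C(x)^r$ with the following property. For each $H\in\bQ[z,Y_1,\dots,Y_r]$ and each sufficiently large multiple $k$ of $\ell$,
\[
 H(z_k,\ua_k)=0 \iff H(x^N,\ual)=0.
\]
\end{proposition}

The proof uses three known results.
\begin{itemize}
\item[(a)] Let $\cF$ be a field of characteristic zero with an automorphism $\tau$ whose fixed field is algebraically closed, and let $M\in\GL_r(\cF)$. Extend $\tau$ to $\cF[U,1/\det U]$, where $U$ is a matrix of indeterminates, by $\tau(U)=UM$. Let $\cR$ be the quotient by a maximal $\tau$-stable ideal. Then $\cR$ is a product of domains, say $\ell$ in number, which are permuted cyclically by $\tau$. Each of them is the coordinate ring of a torsor over $\cF$ under a linear algebraic group defined over the fixed field \cite[Thm.~1.13 and Cor.~1.16]{PS}.
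\item[(b)] Over a $C_1$ field of characteristic zero, each torsor under a connected linear algebraic group is trivial \cite[Ch.~III, \S2.3]{Se}.
\item[(c)] For each polynomial $H$, the set of $k$ with $H(z_k,\ua_k)=0$ is the union of a finite set and of finitely many arithmetic progressions. This is a case of the dynamical Mordell--Lang theorem of Ghioca and Xie \cite{GX} for maps $(z,\ua)\mapsto(\psi(z),\ua M(z))$ with $\deg\psi\ge2$.
\end{itemize}
The use of (a) and (b) for Mahler equations follows Roques \cite{Rq}.

\begin{proof}
Let $\cF=\bigcup_{N\ge1}\Qbar(z^{1/N})$, with the automorphism $\tau(z^{1/N})=z^{p/N}$. Its fixed field is $\Qbar$, and $\cF$ is $C_1$ by Tsen's theorem. Let $\cS$ be the ring of sequences in $\Qbar$, two sequences being identified when they agree for large $k$. Evaluation at the positive roots $z_k^{1/N}$ embeds $\cF$ in $\cS$ and transforms $\tau$ into the shift. Let $\cR$ be as in (a), and let $J$ be the ideal which defines it.

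We first embed $\cR$ in $\cS$. Choose generators $H_1,\dots,H_t$ of $J$ and express each $\tau(H_i)$ in terms of them. There is $k_0$ such that, for $k\ge k_0$, all the coefficients involved, and those of $M^{\pm1}$, are defined at $z_k$. Since $J$ is a proper ideal, we may also assume that the $H_i$ specialized at $z_{k_0}$ have a common zero $U_{k_0}\in\GL_r(\Qbar)$. Put $U_{k+1}=U_kM(z_k)$. By induction, $U_k$ is a common zero of the $H_i$ specialized at $z_k$. So $U\mapsto(U_k)$ defines a homomorphism $\cR\to\cS$ compatible with $\tau$. It is injective by the maximality of $J$.

The row $\ua_kU_k^{-1}$ is eventually constant, so the coordinates of $(\ua_k)$ belong to $\cR$. The $\ell$ primitive idempotents of $\cR$ are permuted cyclically by the shift, and so they are the characteristic functions of the classes modulo $\ell$. The restrictions of the elements of $\cR$ to the multiples of $\ell$ therefore form one of the domains in (a), which we denote by $\cR_0$.

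Next we show that $\cF$ is algebraically closed in the fraction field of $\cR_0$. Its algebraic closure there is a finite extension $\cF(y)$, of which $\tau^\ell$ is an automorphism. The minimal polynomial $F(x,Y)$ of $y$ has coefficients in $\Qbar(x)$ for some root $x$ of $z$. That of $\tau^\ell(y)$ is $F(x^{p^\ell},Y)$. The two polynomials define the same extension of $\cF$, and $\cF/\Qbar(x)$ is unramified outside $0$ and $\infty$. So they have the same finite set of branch points in $\Qbar^*$. This set is its own inverse image under $x\mapsto x^{p^\ell}$, hence it is empty. A covering of the line which is unramified outside $0$ and $\infty$ is given by a root of $x$, and so $y\in\cF$.

The torsor with coordinate ring $\cR_0$ is thus geometrically irreducible. Its group is then connected, and the torsor is trivial by (b). A connected linear algebraic group over $\Qbar$ is a rational variety. Hence the fraction field of $\cR_0$ is a purely transcendental extension $\cF(t_1,\dots,t_s)$. Put $C=\Qbar(t_1,\dots,t_s)$. For a suitable $N$ and for $x=z^{1/N}$, the sequence $(\ua_k)_{\ell\mid k}$ becomes a row $\ual\in C(x)^r$.

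By construction, $H(x^N,\ual)=0$ if and only if the element $\eta=(H(z_k,\ua_k))_{\ell\mid k}$ of $\cR_0$ is zero. Finally, suppose that $\eta$ has infinitely many zero terms. By (c), it vanishes on an infinite arithmetic progression of multiples of $\ell$. A product of finitely many of its shifts $\tau^{i\ell}(\eta)$ is then zero. As $\cR_0$ is a domain, this forces $\eta=0$.
\end{proof}

\section{From series to numbers}
\label{sec:numbers}

We keep the notation of Section \ref{sec:rec} and identify $z$ with $x^N$. The next proposition turns normality into a construction of integer polynomials. The remaining statements of the introduction follow from it.

\begin{proposition}
\label{prop:transfer}
Let $\uf\in\bQ[[z]]^r$ be a column of series converging near $0$, and suppose that $\xi=\ua_k\uf(z_k)$ for all large $k$. Suppose also that $g=\ual\,\uf(x^N)\in C((x))$ is normal in some degree $n\ge1$. Then, for each $\eps>0$ and each sufficiently large $X$, there are linearly independent polynomials $P_0,\dots,P_n\in\bZ[T]$ of degree at most $n$ such that
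\begin{equation}
\label{eq:basis}
 \|P_i\|\le X \quad\text{and}\quad |P_i(\xi)|\le X^{-n+\eps} \qquad(0\le i\le n).
\end{equation}
Moreover, $|R(\xi)|\gg\|R\|^{-n-\eps}$ for each non-zero $R\in\bZ[T]$ of degree at most $n$.
\end{proposition}

\begin{proof}
Fix $\eta$ with $0<\eta<1/3$. Let $\delta(e)$ be the dimension over $\bQ(z)$ of the span of the monomials of degree at most $e$ in the coordinates of $\ual$. Since $1\le\delta(e)\le(e+1)^r$, there is $e$ such that
\[
 \delta(e+n)\le\Big(1+\frac{\eta}{2n+2}\Big)\delta(e).
\]
Put $\delta=\delta(e)$. Choose monomials $\mu_i$ of degree at most $e$, and $\nu_l$ of degree at most $e+n$, whose values at $\ual$ form bases of the two corresponding spaces. For a column $\uY$ of $r$ indeterminates and for $0\le j\le n$, we have identities
\begin{equation}
\label{eq:ident}
 \mu_i(\ual)(\ual\uY)^j=\sum_l\nu_l(\ual)H_{ijl}(z,\uY)
 \quad\text{with}\quad H_{ijl}\in\bQ(z)[\uY].
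\end{equation}
To each $\uc=(c_{ij})\in\bQ[z]^{\delta(n+1)}$, we attach
\[
 P_\uc(T)=\sum_{i,j}c_{ij}(z)\mu_i(\ual)T^j
 \quad\text{and}\quad
 R_{\uc,l}(z)=\sum_{i,j}c_{ij}(z)H_{ijl}(z,\uf(z)).
\]
Then $P_\uc(g)=\sum_l\nu_l(\ual)R_{\uc,l}$. The series $R_{\uc,l}\in\bQ((z))$ converge in a punctured neighbourhood of $0$, and their poles at $0$ have bounded order.

Let $h$ be a large integer and let $m$ be the integer part of $(n+1)(1-\eta)h$. Let $W$ be the vector space over $\bQ$ of those $\uc$ of degree less than $h$ for which $\ord R_{\uc,l}\ge m$ for each $l$. Counting unknowns and equations, we find
\begin{equation}
\label{eq:dimW}
 \dim W\ge(n+1)\delta h-\delta(e+n)m-O(1)\ge\Big(n+\frac12\Big)\delta\eta h-O(1),
\end{equation}
with implied constants independent of $h$.

We claim that, for large $h$, the polynomials $P_\uc$ with $\uc\in W$ span a space of dimension $n+1$ over $C(x)$. Otherwise, one of their coefficients is a fixed linear combination of the other $n$. Then $W$ spans over $\bQ(z)$ a space of dimension at most $n\delta$. For each $h'$, the leading coefficient vectors of the elements of $W$ of degree $h'$ therefore span a space of dimension at most $n\delta$ over $\bQ$. On the other hand, let $\uc\in W$ be non-zero of degree $h'$. After multiplication by a fixed denominator, $P_\uc$ becomes a non-zero element of $C[x,T]$ of degree at most $Nh'+O(1)$ in $x$. Its value at $g$ has order at least $Nm-O(1)$. The normality of $g$ thus gives $h'\ge(1-\eta)h-O(1)$. Summing over the possible values of $h'$, we obtain $\dim W\le n\delta\eta h+O(1)$. This contradicts \eqref{eq:dimW} and proves the claim.

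For each large $h$, choose $n+1$ elements $\uc$ of $W$, with integer coefficients, such that the $P_\uc$ are linearly independent over $C(x)$. By \eqref{eq:rec} and the inequality $B_0\cdots B_{k-1}\le B_k$, there are a constant $\kappa$ and positive integers $D_k$ such that $D_k\ua_k\in\bZ^r$ and such that $D_k$ and the coordinates of $D_k\ua_k$ have absolute value at most $B_k^\kappa$. For the chosen elements $\uc$, put
\[
 P_{\uc,k}(T)=B_k^hD_k^e\sum_{i,j}c_{ij}(z_k)\mu_i(\ua_k)T^j\in\bZ[T].
\]
Let $k$ be a large multiple of $\ell$. By Proposition \ref{prop:param}, the determinant of these $n+1$ polynomials is not zero, and the identities \eqref{eq:ident} remain valid with $(z_k,\ua_k)$ in place of $(z,\ual)$. Hence $P_{\uc,k}(\xi)=B_k^hD_k^e\sum_l\nu_l(\ua_k)R_{\uc,l}(z_k)$, and
\[
 \|P_{\uc,k}\|\ll B_k^{h+\kappa e},\qquad
 |P_{\uc,k}(\xi)|\ll B_k^{h+\kappa(e+n)-m},
\]
with constants which may depend on $h$ but not on $k$.

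Fix $h_0$ such that the claim holds for $h\ge h_0$ and such that $\eta h_0\ge\kappa(e+n)+2$. For $h_0\le h\le p^\ell h_0$ and for each large multiple $k$ of $\ell$, we get
\[
 \|P_{\uc,k}\|\le B_k^{(1+\eta)h},\qquad
 |P_{\uc,k}(\xi)|\le B_k^{-(n-(n+2)\eta)h}.
\]
When these products $hp^k$ are listed in increasing order, consecutive terms have ratio at most $1+\eta$. So each large $X$ satisfies $B_k^{(1+\eta)h}\le X\le B_k^{(1+\eta)^2h}$ for one such pair $(h,k)$. This gives \eqref{eq:basis} if $\eta$ is small enough in terms of $\eps$.

Finally, assume $\eps<1$ and let $R\in\bZ[T]$ be non-zero of degree at most $n$. Then $R$ and some $n$ of the $P_i$ are linearly independent. In their determinant, we may replace the constant coefficients by the values at $\xi$. This gives
\[
 1\le(n+1)!\,\big(|R(\xi)|X^n+\|R\|X^{\eps-1}\big).
\]
Choosing $X^{1-\eps}=c\|R\|$ with a large constant $c$, we obtain $|R(\xi)|\gg\|R\|^{-n/(1-\eps)}$. As $\eps$ is arbitrary, the last assertion follows.
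\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:auto}]
Let $\cN$ be the set of generating series of the sequences in the kernel of $(u_i)$. Choose a basis $f_1=1,f_2,\dots,f_r$ of the span of $\cN\cup\{1\}$ over $\bQ(z)$, with $f_2,\dots,f_r\in\cN$, and let $\uf$ be the corresponding column. Each element of $\cN$ is a combination over $\bZ[z]$ of the series $v(z^p)$ with $v\in\cN$. So $\uf(z)=M(z)\uf(z^p)$ for a matrix $M$ over $\bQ(z)$. This matrix is invertible because the $f_i$ are linearly independent.

For each $k$, the number $\xi$ is a rational combination of the values $v(z_k)$ with $v\in\cN$. Hence $\xi=\ua_{k_0}\uf(z_{k_0})$ with $\ua_{k_0}\in\bQ^r$, for some $k_0$ such that $M(z_k)$ is defined and invertible for $k\ge k_0$. Defining $\ua_k$ by \eqref{eq:rec}, we get $\xi=\ua_k\uf(z_k)$ for each $k\ge k_0$.

Let $\ual=(\alpha_1,\dots,\alpha_r)$ be given by Proposition \ref{prop:param}. Since $\xi$ is irrational, $\alpha_2,\dots,\alpha_r$ are not all zero. The decompositions used in the proof of Lemma \ref{lemma:normal} show that the series $f_i(x^N)$ are linearly independent over $C(x)$. So $g=\ual\,\uf(x^N)$ is not rational. Its product with a common denominator of the $\alpha_i$ is a $p$-automatic series in $x$. By Theorem \ref{thm:series} and Lemma \ref{lemma:normal}, $g$ is normal in the degrees $d_j-1$ for a sequence $(d_j)$ of the required kind. Proposition \ref{prop:transfer} then shows that $\xi$ is transcendental and that $w_n(\xi)=n$ in these degrees.
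\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order1}]
Take $p=2$ and
\[
 \uf=\begin{pmatrix}1\\ f\end{pmatrix},\qquad
 M=\begin{pmatrix}1&0\\-Q_0/Q_1&Q_2/Q_1\end{pmatrix},\qquad
 \ua_0=(0,1).
\]
The rows defined by \eqref{eq:rec} satisfy $\xi=\ua_k\uf(z_k)$, and their second coordinate never vanishes. So $g=\alpha_1+\alpha_2f(x^N)$ with $\alpha_2\ne0$. By Theorem \ref{thm:series} and Lemma \ref{lemma:normal}, $g$ is normal in each degree $2^j-1$, and Proposition \ref{prop:transfer} applies. The last assertion holds because each interval $[n,2n-1]$ contains an integer of the form $2^j-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:approx}]
If $|\xi-\alpha|\le1$, the minimal polynomial $R$ of $\alpha$ satisfies $|R(\xi)|\ll H(\alpha)|\xi-\alpha|$. This gives (i).

For the other parts we follow \cite{DS}. As $\eps$ may be taken arbitrarily small, constant factors can be ignored. Let $F\in\bR[T]$ have degree at most $n$. Rounding its coordinates in the basis \eqref{eq:basis}, we find $P\in\bZ[T]$ of degree at most $n$ with
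\[
 \|P-F\|\le(n+1)X \quad\text{and}\quad |P(\xi)-F(\xi)|\le(n+1)X^{-n+\eps}.
\]
The choice $F=\theta$ gives (iii).

Now let $c$ be a large constant. Take either $F=cX(T-\xi)$ and $Q=P$, or
\[
 4F=cX(T-\xi)-\xi^{n+1}-2 \quad\text{and}\quad Q=T^{n+1}+4P+2.
\]
In both cases $\|Q\|\ll X$, $|Q'(\xi)|\ge X$ and $|Q(\xi)|\ll X^{-n+\eps}$. The root $\alpha$ of $Q$ nearest to $\xi$ therefore satisfies $H(\alpha)\ll X$ and
\[
 0<|\xi-\alpha|\le(n+1)\frac{|Q(\xi)|}{|Q'(\xi)|}\ll X^{-n-1+\eps}.
\]
In the first case $\alpha$ has degree at most $n$. In the second case it is an algebraic integer of degree $n+1$, by Eisenstein's criterion. Letting $X$ tend to infinity, we obtain (ii).
\end{proof}

\end{document}
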